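\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EXP}{\mathbb{E}}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{On the estimation of the mean of a random vector from a quantum sampler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of the mean of a heavy-tailed random vector when the program that generates it can be run on a quantum computer. For every norm and every covariance bound, we determine up to a universal constant the number of runs needed for an accurate estimate at a fixed confidence level. It is proportional to the square root of the first Dirichlet eigenvalue of the unit ball, and Gaussian vectors are as hard as any others. Higher confidence costs an additive term that does not depend on the dimension.
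\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$ with mean $\mu$ and a finite covariance matrix. We write $|\cdot|$ for the Euclidean norm and $c,C$ for positive universal constants whose values may change.

Joly, Lugosi, and Oliveira \cite{JLO} asked whether $\mu$ can be estimated as well as it can for Gaussian data. They came within a $\log\log d$ term of this goal under a fourth-moment assumption and a condition on the sample size. Lugosi and Mendelson \cite{LM} then proved that, for $n\ge C\log(1/\delta)$ independent observations of any $X$ with covariance $\Sigma$, there is an estimator such that, with probability at least $1-\delta$,
\begin{equation}\label{eq:LM}
|\wh\mu-\mu|\le C\left(\sqrt{\frac{\Tr(\Sigma)}{n}}+\sqrt{\frac{\lambda_1\log(1/\delta)}{n}}\right).
\end{equation}
Here $\lambda_1\ge\dots\ge\lambda_d$ are the eigenvalues of $\Sigma$. The bound is attainable in polynomial time (Hopkins \cite{Hop}). For other norms, see \cite{LMnorms,BM,ACHLZ}.

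In Monte Carlo computations the observations come from a program, and a quantum computer can run that program in superposition and in reverse. The rate $n^{-1/2}$ then improves to $n^{-1}$, and the questions behind (\ref{eq:LM}) arise again. What is the best accuracy? Do heavy tails cost anything? Does the price of confidence grow with the dimension? This paper takes up these questions for an arbitrary norm. We first describe the model and recall the real-valued case.

\subsection{Quantum samplers and real-valued random variables}

Fix a standard $\sigma$-finite measure space $\Omega$, a measurable map $x:\Omega\to\R^d$, and a unit vector $e\in L^2(\Omega)$, all known to the statistician. A \emph{sampler} is an unknown unitary operator $U$ on $L^2(\Omega)$. It defines the unit vector $\psi=Ue$ and the random vector $X=x(\omega)$, where $\omega$ has density $|\psi|^2$.

An estimator with $n$ \emph{calls} acts on the tensor product of $L^2(\Omega)$ with a separable Hilbert space. It applies $U$ or $U^{-1}$ at most $n$ times, possibly controlled by the second factor. Between calls it applies arbitrary unitaries that do not depend on $U$, and at the end it makes a measurement whose outcome is $\wh\mu$. Intermediate measurements are allowed, since they can be deferred. One call followed by a measurement gives an ordinary observation of $X$. This is the usual black-box model \cite{Mon,KO}, with continuous registers permitted.

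For $d=1$, Kothari and O'Donnell \cite{KO}, improving on Montanaro \cite{Mon} and Hamoudi \cite{Ham}, showed that the optimal error at a fixed confidence level is of order $\sqrt{\mathrm{Var}(X)}/n$. A median of independent repetitions gives $\sqrt{\mathrm{Var}(X)}\log(1/\delta)/n$ with probability $1-\delta$.

\subsection{Quantum estimation of a mean vector}

For $n\ge d$, Cornelissen, Hamoudi, and Jerbi \cite{CHJ} obtained errors
\begin{equation}\label{eq:CHJ}
\frac{\sqrt{\Tr(\Sigma)}\,\log(d/\delta)}{n}\qquad\text{and}\qquad\frac{\sqrt{d\,\Tr(\Sigma)}\,\log(d/\delta)}{n}
\end{equation}
in the maximum norm and the Euclidean norm, respectively, with $n$ calls up to further logarithmic factors. Tang \cite{Tang} removed those further factors. The lower bounds of \cite{CHJ} match the Euclidean rate up to logarithms for the worst $\Sigma$ of a given trace. In (\ref{eq:CHJ}) the confidence multiplies the dimension-dependent term, as it did in the bound of Minsker \cite{Min} that preceded (\ref{eq:LM}).

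Let $\|\cdot\|$ be any norm on $\R^d$ and let $\Sigma$ be positive definite. Denote by $N(\epsilon,\delta)$ the smallest $n$ such that, for every $(\Omega,x,e)$, some estimator with $n$ calls satisfies $\PROB\{\|\wh\mu-\mu\|>\epsilon\}\le\delta$ for all samplers with $\Cov(X)\preceq\Sigma$. The key quantity is
\[
\nu^2=\inf\left\{\int\nabla\phi^T\Sigma\nabla\phi\ :\ \phi\in H^1(\R^d),\ \int\phi^2=1,\ \phi(z)=0\text{ for }\|z\|>1\right\}.
\]
Thus $\nu$ is the fundamental frequency of the unit ball, viewed as a membrane with a fixed boundary. We also need
\[
\sigma=\max_{|v|=1}\|\Sigma^{1/2}v\|,\qquad \sigma_-=\min_{|v|=1}\|\Sigma^{1/2}v\|,\qquad s^2=\sup_{Z:\ \EXP ZZ^T\preceq\Sigma}\EXP\|Z\|^2 .
\]
The number $\sigma^2$ is the usual weak variance, equal to $\lambda_1$ for the Euclidean norm. We show below that $\sigma\le s\le\nu$. Our main result is the following.

\begin{theorem}\label{thm:main}
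For every norm, every positive definite $\Sigma$, and all $0<\epsilon\le\sigma_-$ and $0<\delta\le1/3$,
\[
c\,\frac{\nu+\sigma\log(1/\delta)}{\epsilon}\ \le\ N(\epsilon,\delta)\ \le\ C\,\frac{\nu+\sqrt{\sigma s}\,\log(1/\delta)}{\epsilon}\ \le\ 2C\,\frac{\nu+\sigma\log^2(1/\delta)}{\epsilon}.
\]
The lower bound holds even if $X$ is known to be Gaussian with covariance $\Sigma$.
\end{theorem}

In particular, $N(\epsilon,\delta)$ is of order $\nu/\epsilon$ whenever $\log(1/\delta)\le\sqrt{\nu/\sigma}$, and at any fixed confidence level. The frequency $\nu$ plays the role that the Gaussian mean width has for ordinary Gaussian observations.

For example, if $\Sigma=I$, then $\nu$ is of order $d^{1/2+1/p}$ for the $\ell_p$ norm, for all $1\le p\le\infty$. (Inscribe a cube for the upper bound and use the Faber--Krahn inequality for the lower bound.) The factor $\log d$ in (\ref{eq:CHJ}) is therefore unnecessary even for the maximum norm, in contrast with the classical setting. We show at the end of the paper that a bound on the trace is enough for this conclusion.

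The condition $\epsilon\le\sigma_-$ asks for an accuracy of one standard deviation in every direction. For the Euclidean norm it can be replaced by $\epsilon\le\sqrt{\lambda_1}$, and the answer is free of the dimension.

\begin{theorem}\label{thm:euclid}
For the Euclidean norm, let $D(\epsilon)=\sum_{i=1}^d\min\{\sqrt{\lambda_i}/\epsilon,\ \lambda_i/\epsilon^2\}$. For all $0<\epsilon\le\sqrt{\lambda_1}$ and $0<\delta\le1/3$,
\[
c\left(D(\epsilon)+\frac{\sqrt{\lambda_1}\log(1/\delta)}{\epsilon}\right)\le N(\epsilon,\delta)\le C\left(D(\epsilon)+\frac{\sqrt{\lambda_1}\log^{4/3}(1/\delta)}{\epsilon}\right).
\]
The lower bound again holds for Gaussian vectors.
\end{theorem}

Solving $D(\epsilon)=n$ shows that, at a fixed confidence level, the optimal error with $n\ge C$ calls is of order
\begin{equation}\label{eq:rate}
\frac1n\sum_{i\le n}\sqrt{\lambda_i}+\bigg(\frac1n\sum_{i>n}\lambda_i\bigg)^{1/2}.
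\end{equation}
So the first $n$ principal components are estimated at the quantum rate and the others at the classical rate. When $\Sigma$ is known, the first term can be obtained up to logarithmic factors by rescaling the estimator of \cite{CHJ}. The new points are the absence of these factors, the additive confidence term, and a lower bound for each individual $\Sigma$.

Under the moment assumption of \cite{JLO}, we obtain the exact counterpart of (\ref{eq:LM}) without any knowledge of the covariance.

\begin{theorem}\label{thm:fourth}
For all $n$ and $0<\delta\le1/3$ there is an estimator with $n$ calls with the following property. Suppose that $X$ has covariance $\Sigma$, that $\EXP\langle v,X-\mu\rangle^4\le\kappa(v^T\Sigma v)^2$ for some $\kappa\ge1$ and all $v\in\R^d$, and that $n\ge C\kappa d^{3/4}(d+\log(1/\delta))$. Then, with probability at least $1-\delta$,
\[
|\wh\mu-\mu|\le C\,\frac{\Tr(\Sigma^{1/2})+\sqrt{\lambda_1}\log(1/\delta)}{n}.
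\]
\end{theorem}

Both terms are necessary by Theorem \ref{thm:euclid}. Three limitations should be noted. Under finite covariance alone, we do not know whether the powers $2$ and $4/3$ of $\log(1/\delta)$ can be lowered to $1$. The estimators of Theorems \ref{thm:main} and \ref{thm:euclid} use the matrix $\Sigma$. Finally, we count only calls to the sampler and make no claim about the cost of the other operations.

The estimator prepares a wave function supported in a small copy of the unit ball, translates it by approximately $\mu$, and measures its position. The translation is carried out in the Fourier domain, as in Jordan's gradient algorithm \cite{Jor}, on which \cite{CHJ,Tang} are also based. Section \ref{sec:phase} shows how to produce the required phases with exponentially small error at an additive cost. It uses the unitary of Kothari and O'Donnell \cite{KO} inside a transducer in the sense of Belovs, Jeffery, and Yolcu \cite{BJY}. Section \ref{sec:upper} constructs the wave function and deals with the tails, partly by a norm truncation as in Catoni and Giulini \cite{CG}. Ground states of a box are familiar as optimal probes in quantum metrology \cite{BDM,GD}.

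Section \ref{sec:lower} contains the lower bounds. The main one limits the growth of a Dirichlet energy during a call, in the spirit of the adversary method \cite{Amb}. The bound in $\delta$ uses an extrapolation argument related to \cite{BCWZ}. The theorems are deduced in Section \ref{sec:proofs}.

\section{From a mean to a phase}\label{sec:phase}

Let $\tau\ge1$ and let $y:\Omega\to[-\tau,\tau]$ be measurable. Expectations are taken with respect to the density $|\psi|^2$, and we assume that $\EXP y^2\le1$. Given $M>0$, the aim of this section is to multiply a state by $e^{iM\EXP y}$. We write $\|\cdot\|_2$ for the norm of any Hilbert space.

Let $W=(W_{jl})_{j,l\in\{0,1\}}$ be a unitary on a space of the form $\C\oplus\cL$. Its \emph{transfer function} is
\[
F(z)=W_{00}+zW_{01}(I-zW_{11})^{-1}W_{10}=\sum_{t\ge0}F_tz^t,\qquad |z|<1 .
\]
It is bounded by $1$, and $F(z)$ is the only number such that $W(1\oplus zv)=F(z)\oplus v$ for some $v\in\cL$. Conversely, by the realization theorem \cite[Chapter 6]{AM}, every analytic function on the unit disc that is bounded by $1$ is the transfer function of a unitary. Choose a unitary $V$ on $\C\oplus\cK$ with transfer function
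\[
g(w)=\exp\left(-M\,\frac{1-w}{1+w}\right).
\]

Put $\cL=\cK\otimes L^2(\Omega)$. Let $V_\psi$ act as $V$ on $\C\oplus(\cK\otimes\psi)$ and as $-I$ on $\cK\otimes\psi^\perp$. It is obtained from the known operator $V_e$ by conjugation with $U$, and so takes two calls. Let $G$ be multiplication by $(1+iy)/(1-iy)$, and define
\[
W=V_\psi\,\big(1\oplus(I\otimes G)\big).
\]
To compute the transfer function of $W$, fix $|z|<1$ and set
\[
\zeta=\frac{1-z}{1+z},\qquad H=\EXP\,\frac{\zeta-iy}{1-i\zeta y},\qquad f=\frac{1-H}{1+H},\qquad \eta=\frac{1+f}{1+z}\cdot\frac{1-iy}{1-i\zeta y}\,\psi .
\]
Since $\re\zeta>0$, we have $\re H>0$ and $|f|<1$. The identities
\[
1+H=(1+\zeta)\,\EXP\,\frac{1-iy}{1-i\zeta y},\qquad I+zG=\frac{(1+z)(1-i\zeta y)}{1-iy},
\]
together with $(1+f)(1+H)=(1+z)(1+\zeta)=2$, give
\[
\eta-\psi\perp\psi,\qquad zG\eta=f\psi-(\eta-\psi).
\]
Let $h\in\cK$ satisfy $V(1\oplus fh)=g(f)\oplus h$. Then $W(1\oplus z\,h\otimes\eta)=g(f)\oplus(h\otimes\eta)$, so the transfer function is $F(z)=g(f)=e^{-MH}$.

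Put $\rho=1/(2\tau)$. If $|z-1|\le\rho$, then $|\zeta|\le\rho$ and $|1-i\zeta y|\ge1/2$. Because
\[
H+i\EXP y=\zeta\,\EXP\,\frac{1+y^2}{1-i\zeta y},
\]
the function $F$ extends analytically to this disc, and
\begin{equation}\label{eq:F}
F(1)=e^{iM\EXP y},\qquad |F(z)|\le e^{4M\rho}\quad\text{for }|z-1|\le\rho .
\end{equation}

Next we recover $F(1)$ from finitely many coefficients $F_t$. Let $J\ge1$ be an integer, and set
\[
L=\lceil9/\rho\rceil,\qquad \ell=\lceil4M\rho\rceil+J+3,\qquad T=\ell L=O(M+J\tau).
\]
Let $N'$ be a sum of $\ell$ independent uniform variables on $\{0,\dots,L-1\}$. Let $N=N'+N''$, where $N''$ is independent and uniform on $\{1,\dots,T\}$. Denote by $\Gamma$ the boundary of the union of the discs $\{|z|<1\}$ and $\{|z-1|<\rho\}$. Cauchy's formula, on contours approaching $\Gamma$ from inside, gives
\[
F(1)-\EXP\sum_{t<N}F_t=\frac1{2\pi i}\oint_\Gamma F(z)\,\frac{\EXP z^{-N}}{z-1}\,dz .
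\]
On $\Gamma$ we have $1\le|z|\le3/2$ and $|z-1|\ge\rho$. Each summand of $N'$ therefore contributes to $|\EXP z^{-N}|$ a factor of at most $2|z|/(L|z-1|)\le\rho/(3|z-1|)$. Hence $|\EXP z^{-N}|\le3^{-\ell}\rho/|z-1|$. Since $\oint_\Gamma\rho|z-1|^{-2}|dz|\le4\pi$, it follows from (\ref{eq:F}) that
\begin{equation}\label{eq:sum}
\Big|F(1)-\EXP\sum_{t<N}F_t\Big|\le2e^{-J-3}.
\end{equation}

This sum is a matrix element of a short circuit. Adjoin to $\cL$ orthonormal vectors $\xi_0,\dots,\xi_{2T}$. Let $A$ be the unitary that applies $W$ to $\C\xi_t\oplus\cL$ successively for $t=0,\dots,2T-1$, each time fixing the other $\xi$'s. It takes $4T$ calls and fixes $\xi_{2T}$. For $j,t<2T$, the entry $\langle\xi_t,A\xi_j\rangle$ equals $F_{t-j}$ if $t\ge j$ and vanishes otherwise. Define
\[
\alpha=\frac1{\sqrt T}\sum_{j<T}\xi_j,\qquad \beta=\frac1{2\sqrt T}\sum_{t<2T}\PROB\{N'+T>t\}\,\xi_t+\gamma\,\xi_{2T},
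\]
where $\gamma\ge0$ makes $\beta$ a unit vector. Then $a=\langle\beta,A\alpha\rangle=\frac12\EXP\sum_{t<N}F_t$, so $|a-F(1)/2|\le e^{-J-3}$ by (\ref{eq:sum}). One round of amplitude amplification \cite{BHMT} produces
\[
-A(I-2\alpha\alpha^*)A^{-1}(I-2\beta\beta^*)A\alpha=(1-4|a|^2)A\alpha+2a\beta .
\]
As $|F(1)|=1$, this vector is within $8e^{-J-3}\le e^{-J}$ of $F(1)\beta$. We record the conclusion.

\begin{proposition}\label{prop:phase}
Let $M>0$, $\tau\ge1$, and let $J\ge1$ be an integer. There are fixed unit vectors $\alpha,\beta$ and a circuit with $O(M+J\tau)$ calls that maps $\alpha$ to within distance $e^{-J}$ of $e^{iM\EXP y}\beta$ whenever $|y|\le\tau$ and $\EXP y^2\le1$. The circuit depends on $y$ only through the operators $G^{\pm1}$.
\end{proposition}

\section{An estimator for an arbitrary norm}\label{sec:upper}

In this section and the next, $\Sigma=I$, and the target accuracy is described by a symmetric convex body $B$ with norm $\|\cdot\|_B$. We write $\nu(B)$ for its fundamental frequency and $r$ for its inradius, so that $\|z\|_B\le|z|/r$. We assume $r\le1$. Fix an integer $J\ge1$ and a number
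\begin{equation}\label{eq:m}
m\ge\max\{2\nu(B),\,2J/r\},\qquad\text{and put}\qquad b=\frac{30m^2}{J},\quad R=\frac{30m^2}{J^2}.
\end{equation}

By (\ref{eq:LM}), $C(d+J)$ ordinary observations give an estimate $\wt\mu$ with $|\wt\mu-\mu|\le1$, except with probability $e^{-2J}$. We condition on such a $\wt\mu$ and set
\[
Z=X-\wt\mu,\qquad \ol Z=Z\,\ind_{\{\|Z\|_B\le R\}}.
\]
Both are known functions of $\omega$, and $\EXP\ol Z\,\ol Z^T\preceq\EXP ZZ^T\preceq2I$. We shall estimate $\EXP\ol Z$.

We begin with the wave function. Let $\phi_0$ be the normalized first Dirichlet eigenfunction of $B$, and let $\wh\phi_0$ be its unitary Fourier transform. Then $\int|u|^2|\wh\phi_0(u)|^2du=\nu(B)^2$. Define $\phi$ by
\[
\wh\phi(u)=c_0\left(\frac{\sin(|u|/m)}{|u|/m}\right)^{2J}\wh\phi_0(u),
\]
where $c_0>0$ is chosen so that $\|\phi\|_2=1$. By the Paley--Wiener theorem, each of the $2J$ factors enlarges the support by at most $1/m$ in Euclidean distance. As $2J/m\le r$, the function $\phi$ is supported in $2B$.

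By Markov's inequality, the ball $\{|u|\le m\}$ has $|\wh\phi_0|^2$-measure at least $3/4$. On this ball each factor is at least $\sin1$, so $c_0\le(4/3)^{1/2}(\sin1)^{-2J}\le2^{2J}$. Therefore
\begin{equation}\label{eq:moment}
\big\||u|^{2J}\wh\phi\big\|_2\le(2m)^{2J},\qquad \big\|\wh\phi\,\ind_{\{|u|>6m\}}\big\|_2\le3^{-2J}.
\end{equation}

Prepare $\wh\phi\otimes\alpha$ and, controlled on $u$, run the circuit of Proposition \ref{prop:phase} with
\[
M=12m,\qquad \tau=b/M,\qquad y_u=-\tau\sin\big(\langle u,\ol Z\rangle/b\big).
\]
Here $\tau=5m/(2J)\ge1$, and the number of calls is $O(m)$ because the calls do not depend on $u$. For $|u|\le6m$ we have $\EXP y_u^2\le2|u|^2/M^2\le1$. By the proposition and (\ref{eq:moment}), the resulting state is within $e^{-J}+2\cdot3^{-2J}\le2e^{-J}$ of
\begin{equation}\label{eq:state}
e^{-i\langle u,\EXP\ol Z\rangle}\,e^{-i\Delta(u)}\,\wh\phi(u)\otimes\beta,\qquad\text{where}\quad \Delta(u)=\EXP\big[b\sin(\langle u,\ol Z\rangle/b)-\langle u,\ol Z\rangle\big].
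\end{equation}

The first factor is the desired translation. The phase $\Delta$ need not be small, but we show that it cannot move the support far. Since $|t-\sin t|\le t^2/2$, we have
\[
|\Delta(u)|\le\frac{\EXP\langle u,\ol Z\rangle^2}{2b}\le\frac{|u|^2}{b}.
\]
Taylor's formula and (\ref{eq:moment}) then give
\[
\bigg\|\Big(e^{-i\Delta}-\sum_{j<J}\frac{(-i\Delta)^j}{j!}\Big)\wh\phi\bigg\|_2\le\frac{(2m)^{2J}}{b^JJ!}\le\left(\frac{4em^2}{bJ}\right)^J\le e^{-J}.
\]
In the original variable, multiplication by $\Delta$ is the operator
\[
h\ \longmapsto\ \frac b{2i}\,\EXP\big[h(\cdot+\ol Z/b)-h(\cdot-\ol Z/b)\big]+i\langle\EXP\ol Z,\nabla h\rangle .
\]
It enlarges the support by at most $(R/b)B=B/J$. The Taylor polynomial thus maps $\phi$ to a function supported in $3B$.

After an inverse Fourier transform, our state is consequently within $3e^{-J}$ of a vector supported in $\EXP\ol Z+3B$. A measurement of the position falls outside this set with probability at most $9e^{-2J}$. We let $\wh\mu$ be the outcome plus $\wt\mu$. This establishes the following.

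\begin{proposition}\label{prop:upper}
Assume (\ref{eq:m}) and $\Cov(X)\preceq I$. The estimator $\wh\mu$ makes $O(m+d)$ calls. With probability at least $1-10e^{-2J}$, we have $|\wt\mu-\mu|\le1$ and
\[
\|\wh\mu-\mu\|_B\le3+\big\|\EXP\big[Z\,\ind_{\{\|Z\|_B>R\}}\big]\big\|_B,
\]
where $Z=X-\wt\mu$ and the expectation is over $X$ only.
\end{proposition}

\section{Lower bounds for Gaussian samplers}\label{sec:lower}

Let $\Omega$ be $\R^d$, with Lebesgue measure and $x(\omega)=\omega$, together with one extra atom whose normalized indicator is $e$. For $\theta\in\R^d$, set
\[
\psi_\theta(\omega)=(2\pi)^{-d/4}e^{-|\omega-\theta|^2/4},\qquad v=v_\theta=\frac{e-\psi_\theta}{\sqrt2},\qquad U_\theta=I-2vv^* .
\]
Then $U_\theta e=\psi_\theta$, so $X$ is normal with mean $\theta$ and covariance $I$. Since $U_\theta^{-1}=U_\theta$, every call has the form $O=I-2vv^*\otimes Q$, where $Q$ is a projection that does not depend on $\theta$. Writing $\partial_i$ for $\partial/\partial\theta_i$ and $v_i=\partial_iv$, we have
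\begin{equation}\label{eq:v}
\langle v,v_i\rangle=0,\qquad \langle v_i,v_j\rangle=\tfrac18\ind_{\{i=j\}},\qquad \|\partial_i^2v\|_2^2=\tfrac3{32}.
\end{equation}
Suppose that an estimator with $n$ calls satisfies $\wh\mu\in\theta+B$ with probability at least $1-\delta$ for every $\theta$, where $\delta\le1/3$.

We first consider a single direction. Choose a unit vector $a$ with $|\langle a,z\rangle|\le r$ on $B$, and let $p(t)$ be the probability that $\langle a,\wh\mu\rangle>0$ when $\theta=ta$. Then $p\le\delta$ on $(-\infty,-r]$ and $p(2r)\ge2/3$. The derivative of a call in $t$ has operator norm at most $1$. Hence $|p'|\le2n$, and so $nr\ge1/18$.

Moreover, $U_{ta}$ extends to an entire function of $t$, and $\|U_{(t+it')a}-U_{ta}\|\le C|t'|$ for real $t$ and $|t'|\le1$. Thus $p$ is entire, with $|p|\le e^{Cnr}$ on the strip $\{|\mathrm{Im}\,t|\le r\}$. Apply the two-constants theorem in this strip with the half-line $(-\infty,-r]$ removed. By scaling, the harmonic measure of the half-line seen from $2r$ is a universal constant $c>0$. We get $2/3\le\delta^ce^{Cnr}$, which together with $nr\ge1/18$ yields
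\begin{equation}\label{eq:lowerdelta}
n\ge c\,\frac{\log(1/\delta)}{r}.
\end{equation}

Now we use all directions at once. Fix weights $w_1,\dots,w_d\in[0,1]$ and put $\ol w=\sum_iw_i$. For a scalar or vector-valued function $\Psi$ of $\theta$, define
\[
\cE(\Psi)=\sum_iw_i\int\|\partial_i\Psi(\theta)\|_2^2\,d\theta .
\]
Let $\nu_w(B)^2$ be the infimum of $\cE(\phi)$ over scalar $\phi\in H^1(\R^d)$ that have $\|\phi\|_2=1$ and vanish outside $B$.

Take a smooth compactly supported $\chi$ with $\int\chi^2=1$. Let $\Psi(\theta)$ be $\chi(\theta)$ times the state of the estimator at a given time. The initial energy is $\cE(\chi)$, which can be made arbitrarily small by dilating $\chi$. Unitaries that do not depend on $\theta$ preserve the energy. For a call, (\ref{eq:v}) gives
\[
\partial_i(O\Psi)=O(\partial_i\Psi+A_i\Psi),\qquad A_i=2(K_i^*-K_i),\qquad K_i=v_iv^*\otimes Q .
\]
The operator norms satisfy $\|A_i\|^2\le1/2$ and $\|\partial_iK_i\|\le\sqrt{3/32}+1/8\le1/2$. By Bessel's inequality, $\sum_i\|K_i^*\Psi\|_2^2\le\|\Psi\|_2^2/8$.

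The corresponding sum for the $K_i$ may be $d$ times larger, so we eliminate it by an integration by parts in $\theta_i$:
\[
\re\!\int\langle\partial_i\Psi,A_i\Psi\rangle=4\,\re\!\int\langle\partial_i\Psi,K_i^*\Psi\rangle+2\,\re\!\int\langle\Psi,(\partial_iK_i)\Psi\rangle .
\]
Expanding the square and using the Cauchy--Schwarz inequality, we obtain
\[
\cE(O\Psi)\le\cE(\Psi)+\sqrt{8\,\cE(\Psi)}+2\ol w+\ol w/2\le\cE(\Psi)+3\sqrt{\cE(\Psi)}+3\ol w .
\]
If $\cE^*$ is the largest energy during the computation, then $\cE^*\le\cE(\chi)+3n\sqrt{\cE^*}+3n\ol w$. Hence
\begin{equation}\label{eq:energy}
\cE^*\le2\cE(\chi)+9n^2+6n\ol w .
\end{equation}

On the other hand, an accurate estimator must end with a large energy. By the spectral theorem, the final state may be written as a function $\Psi(\theta,z)$, square integrable in an auxiliary variable $z$, such that the measurement samples $z$ and returns $\wh\mu(z)$. Let
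\[
q(\theta,z)=\min\big\{1,\ (2-\|\theta-\wh\mu(z)\|_B)_+\big\}.
\]
For each $z$, the function $q\Psi$ vanishes for $\theta\notin\wh\mu(z)+2B$, and $\nu_w(2B)=\nu_w(B)/2$. The set $\{\|\theta-\wh\mu(z)\|_B>1\}$ has $|\Psi|^2$-measure at most $1/3$. Outside it, $q=1$ and $\nabla_\theta q=0$ almost everywhere, while $|\nabla_\theta q|\le1/r$ on it. Therefore
\[
\frac{\nu_w(B)^2}{4}\cdot\frac23\le\cE(q\Psi)\le2\cE^*+\frac{2}{3r^2}.
\]
We insert (\ref{eq:energy}), let $\cE(\chi)\to0$, and use $1/r\le18n$. Together with (\ref{eq:lowerdelta}), this proves the following.

\begin{proposition}\label{prop:lower}
Let $B$ have inradius $r\le1$ and let $\delta\le1/3$. Suppose that an estimator with $n$ calls lies in $\theta+B$ with probability at least $1-\delta$ for each sampler $U_\theta$. Then $n\ge c\log(1/\delta)/r$ and, for all $w\in[0,1]^d$,
\[
\nu_w(B)^2\le C\Big(n^2+n\sum_iw_i\Big).
\]
\end{proposition}

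\section{Combining the bounds}\label{sec:proofs}

Throughout this section, $k=\log(1/\delta)$ and $J=\lceil k\rceil+2$, so that $10e^{-2J}\le\delta/2$. We need two elementary facts about the fundamental frequency.

First, $s\le\nu$. Indeed, a line $\{z_0+tz:t\in\R\}$ meets the unit ball in an interval of values of $t$ of length at most $2/\|z\|$. The one-dimensional Poincar\'e inequality gives $\int\langle z,\nabla\phi\rangle^2\ge(\pi^2/4)\|z\|^2$ for every admissible $\phi$, and it remains to average over $z=Z$. The inequality $\sigma\le s$ follows by taking $Z=\pm\Sigma^{1/2}v$.

Second, consider the ellipsoid $B_\epsilon=\{z:\sum_i\lambda_iz_i^2\le\epsilon^2\}$. A normalized $\phi$ supported in $B_\epsilon$ satisfies $\|z_i\phi\|_2\|\partial_i\phi\|_2\ge1/2$ for each $i$. Multiplying by $\sqrt{w_i\lambda_i}$, summing, and using the Cauchy--Schwarz inequality, we find
\begin{equation}\label{eq:ell1}
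\nu_w(B_\epsilon)\ge\frac1{2\epsilon}\sum_i\sqrt{w_i\lambda_i}.
\end{equation}
In particular, the Euclidean unit ball has frequency at least $d/2$. Conversely, $B_\epsilon$ contains the box with half-sides $a_i$ given by $a_i^2=\epsilon^2/(\sqrt{\lambda_i}\,\Tr(\Sigma^{1/2}))$. Hence
\begin{equation}\label{eq:ell2}
\nu(B_\epsilon)\le\frac\pi2\Big(\sum_ia_i^{-2}\Big)^{1/2}=\frac{\pi\,\Tr(\Sigma^{1/2})}{2\epsilon}.
\end{equation}

\paragraph{Proof of Theorem \ref{thm:main}.}
Replace $X$ by $\Sigma^{-1/2}X$ and put $B=\{z:\|\Sigma^{1/2}z\|\le\epsilon\}$. Then $\nu(B)=\nu/\epsilon$ and $r=\epsilon/\sigma$. Since $\epsilon\le\sigma_-$, the body $B$ lies in the Euclidean unit ball, so $d\le2\nu(B)$.

Proposition \ref{prop:lower} with all weights equal to $1$ gives $n\ge c\sigma k/\epsilon$ and $\nu(B)^2\le C(n^2+n\nu(B))$. This is the lower bound.

For the upper bound, apply Proposition \ref{prop:upper} with $m=2(\nu+J\sqrt{\sigma s})/\epsilon$, which satisfies (\ref{eq:m}). As $\EXP ZZ^T\preceq2I$, we have $\EXP\|Z\|_B^2\le2s^2/\epsilon^2$. By the Cauchy--Schwarz and Markov inequalities,
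\[
\big\|\EXP\big[Z\,\ind_{\{\|Z\|_B>R\}}\big]\big\|_B\le\frac{\sqrt{2\,\PROB\{\|Z\|_B>R\}}}{r}\le\frac{2\sigma s}{\epsilon^2R}\le1 .
\]
So $O(m)$ calls give an error of at most $4\epsilon$, and we replace $\epsilon$ by $\epsilon/4$. The last inequality of the theorem follows from $2k\sqrt{\sigma s}\le\nu+\sigma k^2$.

\paragraph{Proof of Theorem \ref{thm:euclid}.}
We may assume that $\Sigma$ is diagonal. After multiplication by $\Sigma^{-1/2}$, the target body is $B_\epsilon$, with inradius $\epsilon/\sqrt{\lambda_1}\le1$. Take $w_i=\min\{1,\lambda_i/\epsilon^2\}$. Then $\sum_iw_i\le D(\epsilon)$, while (\ref{eq:ell1}) reads $\nu_w(B_\epsilon)\ge D(\epsilon)/2$. Proposition \ref{prop:lower} gives the lower bound.

For the upper bound, split the coordinates according to whether $\lambda_i\ge\epsilon^2$. By (\ref{eq:LM}), those with $\lambda_i<\epsilon^2$ are estimated to accuracy $\epsilon$ from $C(D(\epsilon)+k)$ ordinary observations.

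Theorem \ref{thm:main} applies to the remaining coordinates. Let $S\le\epsilon D(\epsilon)$ be the sum of their $\sqrt{\lambda_i}$. For these coordinates, $\nu\le\pi S/2$ by (\ref{eq:ell2}), $\sigma=\sqrt{\lambda_1}$, and $s^2\le\sqrt{\lambda_1}\,S$. Thus
\[
k\sqrt{\sigma s}\le\big(k^{4/3}\sqrt{\lambda_1}\big)^{3/4}S^{1/4}\le k^{4/3}\sqrt{\lambda_1}+S .
\]
Running both parts with $\epsilon/2$ and $\delta/2$ finishes the proof, since $D(\epsilon/2)\le4D(\epsilon)$.

To obtain (\ref{eq:rate}), call that expression $\Phi$. Splitting the sum that defines $D$ at $i=n$ shows that $D(2\Phi)\le n$. Conversely, if $D(\epsilon)\le n$, then at most $n$ eigenvalues are at least $\epsilon^2$, and it follows that $\Phi\le3\epsilon$.

\paragraph{Proof of Theorem \ref{thm:fourth}.}
We spend half of the calls on ordinary observations and estimate the covariance by medians of means, as in \cite{JLO}. A Vapnik--Chervonenkis argument (cf.\ \cite{Dep}) replaces the net used there.

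The variables $Y_i=(X_{2i}-X_{2i-1})/\sqrt2$ have second moment matrix $\Sigma$ and satisfy $\EXP\langle v,Y_i\rangle^4\le2\kappa(v^T\Sigma v)^2$. Divide them into $\lceil C(d+k)\rceil$ blocks of equal size. By the assumption on $n$, this size is at least $144\kappa$. Call a block \emph{bad} for $v$ if its average of $\langle v,Y_i\rangle^2$ differs from $v^T\Sigma v$ by more than $v^T\Sigma v/3$. By Chebyshev's inequality, this has probability at most $1/8$.

Badness is described by two quadratic inequalities in $v$. By Warren's theorem \cite{War}, the resulting class of sets has VC dimension $O(d)$. Hence, with probability at least $1-\delta/2$, fewer than half of the blocks are bad for each $v$, simultaneously. On this event, the median $V(v)$ of the block averages lies between $\frac23v^T\Sigma v$ and $\frac43v^T\Sigma v$. Choose a symmetric matrix $\wh\Sigma$ with
\[
\tfrac32V(v)\le v^T\wh\Sigma v\le3V(v)\qquad\text{for all }v .
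\]
The matrix $2\Sigma$ is one such choice, and every choice satisfies $\Sigma\preceq\wh\Sigma\preceq4\Sigma$. If $\wh\Sigma$ is singular, then $X$ lies in a known affine subspace, and we work in that subspace.

Let $\wh\lambda_1$ be the largest eigenvalue of $\wh\Sigma$. Take $m=cn$, with $c$ small enough that the estimator of Proposition \ref{prop:upper} makes at most $n/2$ calls. Apply it to $\wh\Sigma^{-1/2}X$ with
\[
B=\{z:|\wh\Sigma^{1/2}z|\le\epsilon\},\qquad \epsilon=\frac{\pi\,\Tr(\wh\Sigma^{1/2})+2J\,\wh\lambda_1^{1/2}}{m}.
\]
Condition (\ref{eq:m}) holds by (\ref{eq:ell2}). Also, $r\le(\pi d+2J)/m\le1/(4\kappa d^{3/4})$ by the assumption on $n$.

It remains to bound the bias. For unit vectors $v$ we have $\EXP\langle v,Z\rangle^4\le16\kappa$, and so $\EXP|Z|^4\le16\kappa d^2$. Since $R\ge1/r^2$, the inequality $\|Z\|_B>R$ implies $|Z|>1/r$. By H\"older's inequality,
\[
\big\|\EXP\big[Z\,\ind_{\{\|Z\|_B>R\}}\big]\big\|_B\le\frac1r\sup_{|v|=1}\EXP\big[|\langle v,Z\rangle|\,(r|Z|)^3\big]\le16\kappa d^{3/2}r^2\le1 .
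\]
With probability at least $1-\delta$, the error is therefore at most $4\epsilon$. Since $\wh\Sigma\preceq4\Sigma$, this is the claimed bound.

\paragraph{A bound on the trace only.}
Suppose we know only that $\Tr(\Cov(X))\le t$, and let $\epsilon\le\sqrt t$. We show that $O(\sqrt t/\epsilon)$ calls estimate all coordinates of $\mu$ simultaneously to within $\epsilon$, with probability at least $0.9$.

Let $\wt\mu$ be a single observation. With probability at least $0.99$, the vector $Z=X-\wt\mu$ satisfies $\EXP|Z|^2\le101t$. Let $\phi$ be the normalized product of the functions $\cos(\pi z_i/2\epsilon)$ on $[-\epsilon,\epsilon]^d$. Under the density $|\wh\phi|^2$, the coordinates of $u$ are independent and centered, with variance $\pi^2/(4\epsilon^2)$. By Markov's inequality, $\EXP\langle u,Z\rangle^2\le M^2:=25000\,t/\epsilon^2$ outside a set of $u$ of measure $0.01$.

Run the circuit of Section \ref{sec:upper} with this $\phi$ and $M$, with $\ol Z=Z$, $b=100M^2$, $\tau=b/M$, and $J=5$. It makes $O(M)$ calls. Outside the exceptional set, the phase in (\ref{eq:state}) satisfies $|\Delta|\le1/200$. The final state is thus within $0.2+e^{-5}+1/200<0.22$ of the translate of $\phi$ by $\EXP Z$. The measurement fails with probability less than $0.05$, which proves the claim.

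\end{document}
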